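\documentclass[12pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amscd}

\newtheorem{theo}{Theorem}[section]
\newtheorem{exam}[theo]{Examples}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}
\newtheorem{defi}[theo]{Definition}

\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\C{\mathbb C}
\def\A{\mathbb A}\def\PP{\mathbb P}\def\D{\mathbb D}\def\Gm{\mathbb G_m}
\def\cC{\mathcal C}\def\cB{\mathcal B}\def\cS{\mathcal S}
\def\cH{\mathcal H}\def\cO{\mathcal O}
\def\an{\mathrm{an}}\def\et{\mathrm{\acute et}}\def\Ltr{\Lambda_{\mathrm{tr}}}
\def\DM{\mathrm{DM}^{\mathrm{eff}}}\def\RG{R\Gamma}
\def\Spec{\operatorname{Spec}}\def\Pic{\operatorname{Pic}}
\def\Tr{\operatorname{Tr}}\def\dv{\operatorname{div}}
\def\iHom{\underline{\mathrm{Hom}}}
\def\pf{\medskip\noindent\textbf{Proof}\ }
\newcommand{\claim}[1]{\medskip\noindent\textbf{Claim #1:}\ }
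\def\itm{\smallskip\noindent}

\begin{document}

\title{\Large The Kato--Kuzumaki conjecture for function fields over Laurent series fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
Izquierdo \cite{Iz} proved that function fields of complex varieties satisfy the conjecture of Kato and Kuzumaki \cite{KK}, which describes cohomological dimension by means of Milnor $K$-theory and hypersurfaces of small degree. Gambardella and Kartas \cite{GK} extended this to the fields $\C(x_1,\dots,x_m)((t_1))\cdots((t_n))$. We show that the conjecture holds when function fields and Laurent series fields are formed in any order, starting from an algebraically closed field of characteristic zero. The smallest new case is $\C((t))(x)$.

\medskip\noindent
For a scheme $X$ of finite type over a field $F$, let $N_q(X/F)\subseteq K^M_q(F)$ be the subgroup generated by the norms from the residue fields of the closed points of $X$.

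\begin{defi}
A field $F$ has the property $C_i^q$ if $N_q(X/F')=K_q^M(F')$ for every finite extension $F'/F$ and every hypersurface $X\subset\PP^N_{F'}$ of degree $d\ge1$ with $d^i\le N$.
\end{defi}

\noindent
In characteristic zero the conjecture says that $F$ is $C_i^q$ if and only if $\mathrm{cd}(F)\le i+q$. It fails for certain fields constructed by transfinite induction \cite{Me}, \cite{CM}, and the problem is to decide it for the fields of algebraic and arithmetic geometry. We treat the following ones.

\begin{defi}
A tower field is a field $F$ with subfields $k=F_0\subset F_1\subset\dots\subset F_m=F$ such that $k$ is algebraically closed of characteristic zero and each $F_a$ is either finitely generated over $F_{a-1}$ or equal to $F_{a-1}((t))$. Put $d_a=\mathrm{trdeg}(F_a/F_{a-1})$ in the first case and $d_a=1$ in the second. We call $n=\sum d_a$ the dimension of $F$.
\end{defi}

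\begin{exam}
\rm The following are tower fields.

\itm (i) The function field of a $d$-dimensional variety over $\C((t))$, with $n=d+1$.

\itm (ii) The function field of a $d$-dimensional variety over $\C((t_1))\cdots((t_m))$, with $n=d+m$.

\itm (iii) The field $\C((s))(x)((t))(y)$, with $n=4$.
\end{exam}

\noindent Our main result is this.

\begin{theo}\label{main}
Let $F$ be a tower field of dimension $n$, and let $i,q\ge0$.

\itm (a) One has $\mathrm{cd}(F)=n$, and $F$ is $C_i^q$ if and only if $i+q\ge n$.

\itm (b) If $i+q\ge n$, then $N_q(X/F)=K^M_q(F)$ for every projective $F$-scheme $X$ which has a point over each $C_i$-field containing $F$.

\itm (c) If $q\ge n-1$, then $N_q(X/F)=K^M_q(F)$ for every smooth projective rationally connected variety $X$ over $F$.
\end{theo}

\begin{rem}
\rm (a) The property $C_n^0$ follows from the theorems of Tsen, Lang, Nagata and Greenberg \cite{Gr}, and $C_0^n$ follows from the norm residue theorem. The issue is the range $0<i<n$.

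\itm (b) The conjecture was known for $k((s))((t))$ by Wittenberg \cite{Wi}, for finite extensions of $k(x_1,\dots,x_m)$ and $k(x_1,\dots,x_m)((t))$ by \cite{Iz}, and for $k(x_1,\dots,x_m)((t_1))\cdots((t_n))$ by \cite{GK}. In all these towers the Laurent series come last.

\itm (c) For function fields over complete fields there are partial results for curves over $p$-adic and higher local fields \cite{IL}, \cite{Ga}. Transfer principles for variants of the properties $C_i^q$ are proved in \cite{GS}. To our knowledge even the property $C_1^1$ for $\C((t))(x)$ was open.

\itm (d) We prove nothing in positive residue characteristic, or for fields such as $\C((x,y))$.
\end{rem}

\noindent
Theorem \ref{main} is deduced from a descent property of higher Chow groups with finite coefficients, which is better suited to induction. We define it in section 1, where we see that it implies the statements on norms and passes to function fields. In section 2 we reduce it to Suslin homology and verify it for algebraically closed fields. The main point is that it passes to completions (section 5). This rests on a rigidity theorem for analytic discs (section 3), which implies that Suslin homology with finite coefficients is locally constant in families over a complete field (section 4).

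\section{Fields with descent}

All fields have characteristic zero. We fix a prime $\ell$ and put $\Lambda=\Z/\ell$.

For $j\ne1$ let $\cC_j$ be the class of $C_j$-fields, that is, of fields over which every form of degree $d$ in more than $d^j$ variables has a non-trivial zero. Thus $\cC_0$ consists of the algebraically closed fields. Let $\cC_1$ be the class of those $C_1$-fields over which every smooth projective rationally connected variety has a point. This extra condition only serves for Theorem \ref{main} (c). We use two properties of these classes.

\itm (1.0.1) If $L\in\cC_j$ and $L'/L$ is finitely generated of transcendence degree at most $r$, then $L'\in\cC_{j+r}$.

\itm (1.0.2) The class $\cC_j$ is closed under ultraproducts.

\itm
The first is the theorem of Tsen, Lang and Nagata, combined for $j+r=1$ with the theorem of Graber, Harris and Starr \cite{GHS} and with Weil restriction. The second follows from \L o\'s's theorem, rational connectedness being an open condition in smooth projective families.

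\begin{defi}
\rm (a) A projective morphism $X\to Y$ of quasi-projective schemes over a $\Q$-algebra $A$ is a \emph{$j$-envelope} if $X(L)\to Y(L)$ is surjective for every $A$-algebra $L\in\cC_j$.

\itm (b) For a quasi-projective scheme $Y$ over a field $k$ and $r\in\Z$, let $z_r(Y)$ be Bloch's cycle complex \cite{Bl} with coefficients in $\Lambda$. In degree $m$ it is generated by the subvarieties of dimension $r+m$ of $Y\times\Delta^m$ which meet the faces properly. For a projective morphism $X\to Y$ let $z_r(X/Y)$ be the total complex of
$$
\cdots\to z_r(X\times_YX\times_YX)\to z_r(X\times_YX)\to z_r(X)\to z_r(Y),
$$
where the maps are alternating sums of push-forwards.

\itm (c) The field $k$ satisfies $D(j,r)$ if $z_r(X/Y)$ is acyclic for every $j$-envelope of projective $k$-schemes. It satisfies $D_n$ if it satisfies $D(j,j-n)$ for all $j\ge0$.
\end{defi}

\begin{lem}\label{spread}
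(a) Let $k=\varinjlim A_\alpha$ be a filtered colimit of $\Q$-algebras. A $j$-envelope over $k$ comes from a $j$-envelope over some $A_\alpha$.

\itm (b) If $k$ satisfies $D(j,r)$, then $z_r(X/Y)$ is acyclic for every $j$-envelope of quasi-projective $k$-schemes, and $k$ satisfies $D(j,r-1)$.
\end{lem}

\pf (a) Choose a model $X\to Y$ over some $A_\alpha$. If the assertion fails, then for all $\beta\ge\alpha$ there are an $A_\beta$-algebra $L_\beta\in\cC_j$ and a point of $Y(L_\beta)$ which does not lift. Take an ultrafilter containing all sets $\{\beta\mid\beta\ge\beta_0\}$. The ultraproduct $L$ is a $k$-algebra in $\cC_j$, and the resulting point of $Y(L)$ does not lift. This is a contradiction.

(b) Extend $X\to Y$ to a morphism $\overline X\to\overline Y$ of projective schemes, put $Z=\overline Y\setminus Y$, and add $Z$ to $\overline X$ as a disjoint component. Then $\overline X\to\overline Y$ and its restriction over $Z$ are $j$-envelopes, and Bloch's localization theorem gives the first assertion. For the second, apply the first to $X\times\A^1\to Y\times\A^1$ and use homotopy invariance. q.e.d.

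\begin{theo}\label{norms}
Assume that $F$ satisfies $D_n$ for every prime $\ell$. If $X\to\Spec F$ is an $i$-envelope and $i+q\ge n$, then $N_q(X/F)=K_q^M(F)$.
\end{theo}

\pf By Lemma \ref{spread} (b) the complex $z_{-q}(X/\Spec F)$ is acyclic. Every complex $z_{-q}(Y)$ vanishes in degrees below $q$, so
$$
H_q(z_{-q}(X))\longrightarrow H_q(z_{-q}(\Spec F))=K^M_q(F)/\ell
$$
is surjective. The identification on the right is the theorem of Nesterenko--Suslin and Totaro \cite{NS}, \cite{To}, and it is compatible with norms. The group on the left is generated by closed points of $X\times\Delta^q$, and these lie over closed points of $X$. Hence $K^M_q(F)/N_q(X/F)$ is $\ell$-divisible for every $\ell$. It is also killed by the degree of a closed point of $X$, so it is zero. q.e.d.

\begin{prop}\label{trdeg}
If $k$ satisfies $D_n$, then every extension $F/k$ of transcendence degree $d$, finitely generated or not, satisfies $D_{n+d}$.
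\end{prop}

\pf Write $F$ as a filtered union of \'etale $k[x_1,\dots,x_d]$-algebras $A$. By Lemma \ref{spread} (a), a $j$-envelope $X\to Y$ over $F$ comes from $j$-envelopes $X_A\to Y_A$ for all large $A$. These are also $j$-envelopes over $k$. One has $z_r(X/Y)=\varinjlim z_{r+d}(X_A/Y_A)$, and for $r=j-n-d$ the complexes on the right are acyclic by Lemma \ref{spread} (b). q.e.d.

\section{Reduction to Suslin homology}

We use Voevodsky's theory \cite{Vo}, \cite{MVW}, always with coefficients in $\Lambda$. A complex $P$ of presheaves with transfers on smooth $k$-schemes has a motive $M(P)$ in $\DM(k)$, and $\RG(k,M(P))$ is the Suslin complex $C_*P(k)$. We call a complex connective if it lives in homological degrees $\ge0$. The following dimension shifting, of a kind familiar from \cite{SV} and \cite{FV}, will be needed twice.

\begin{lem}\label{shift}
Let $\mathcal A$ be a category of additive presheaves of $\Lambda$-modules, and let $\cS$ be a Serre subcategory closed under direct sums. Let $\Phi:D(\mathcal A)\to D(\Lambda)$ be an exact functor which preserves direct sums and connectivity. Assume that every section of every $P\in\cS$ lies in the image of a map $B\to P$, where $B$ is a connective complex with homology in $\cS$ and $\Phi(B)=0$. Then $\Phi$ kills every connective complex with homology in $\cS$.
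\end{lem}

\pf We show by induction on $m\ge0$ that $H_i\Phi$ vanishes on all such complexes for $i<m$. The case $m=0$ is clear. Assume the statement for $m$, and let $P\in\cS$. Taking direct sums we find $B\to P$ as in the assumption which is surjective on $H_0$. Its fibre $B'$ is connective with homology in $\cS$, so $H_m\Phi(P)\cong H_{m-1}\Phi(B')=0$. The statement for $m+1$ follows by truncation. q.e.d.

\medskip
Let $\cB$ be the category of additive presheaves of $\Lambda$-modules on smooth \emph{projective} $k$-schemes and finite correspondences. For $P\in\cB$ and a field $L\supset k$ put $P(L)=\varinjlim P(V)$, the colimit being over the morphisms $\Spec L\to V$ with $V$ smooth and projective. By resolution of singularities this colimit is filtered, and the smooth projective models of the finitely generated subfields of $L$ are cofinal. In particular $P\mapsto P(L)$ is exact.

Resolve a complex $P$ in $\cB$ by direct sums of presheaves $\Ltr(V)$, and read the resolution as a complex of presheaves on all smooth schemes. We call its motive $M'(P)$. For $w\ge0$ the functor
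$$
\Phi_w(P)=\RG(k,M'(P)(w)[w])
$$
preserves direct sums. It preserves connectivity because $M(V)(w)[w]$ is a summand of $M(V\times\Gm^w)$.

For $r\ge0$ let $Z_r(Y)=z_{\mathrm{equi}}(Y,r)\otimes\Lambda$ be the presheaf with transfers of equidimensional $r$-cycles on $Y$. For smooth connected $U$, the group $Z_r(Y)(U)$ embeds into the group of $r$-cycles on $Y_{k(U)}$ with coefficients in $\Lambda$. By flattening and resolution, each cycle on $Y_{k(U)}$ extends to all sufficiently large smooth projective models of $k(U)$. So $Z_r(Y)(L)$ is the group of $r$-cycles on $Y_L$ with coefficients in $\Lambda$. We form $Z_r(X/Y)$ from the fibre powers of $X$ over $Y$ as before.

\begin{lem}\label{cycles}
For a morphism $X\to Y$ of projective $k$-schemes and $r,w\ge0$ one has
$$
\Phi_0(Z_r(X/Y))\simeq z_r(X/Y),\qquad \Phi_w(Z_0(X/Y))[w]\simeq z_{-w}(X/Y).
$$
\end{lem}

\pf We first show that the natural map $M'(Z_r(Y))\to M(Z_r(Y))$ is an isomorphism. Let $P$ be the cone of a resolution of $Z_r(Y)$ in $\cB$, read on all smooth schemes, and let $p\in P_a(U)$ be a cycle with $U$ smooth and connected. It extends to a section $\overline p$ over a smooth projective model $V$ of $k(U)$ which dominates a compactification of $U$. The section $\overline p$ is a cycle, since it is one generically. As $P(V)$ is acyclic, $p$ becomes a boundary on the preimage of $U$ in $V$, which is proper and birational over $U$. Hence the homology presheaves of $P$ have zero cdh-sheafification. Such presheaves have zero motive \cite[Theorem 5.5]{FV}.

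Next, for quasi-projective $Y$ the inclusion $C_*Z_r(Y)(k)\to z_r(Y)$ is a quasi-isomorphism (\cite{Su2}, \cite[4.2.9]{Vo}), and it commutes with push-forward. This gives the first formula. The second follows from the natural isomorphisms $M(Z_0(Y))(w)[2w]\cong M(Z_0(Y\times\A^w))$ \cite[4.1.7, 4.1.8]{Vo} and $z_{-w}(Y)\simeq z_0(Y\times\A^w)$. q.e.d.

\medskip\noindent The next notion is modelled on the hyperenvelopes of Gillet and Soul\'e \cite{GiS}.

\begin{defi}
\rm A \emph{$j$-hyperenvelope} is an augmented semi-simplicial scheme $V_\bullet=(V_a)_{a\ge-1}$ with smooth projective terms such that, for each $a\ge0$, the map from $V_a$ to the matching scheme
$$
\{(v_0,\dots,v_a)\in V_{a-1}^{a+1}\mid d_\mu v_\nu=d_{\nu-1}v_\mu\ \text{for }\mu<\nu\}
$$
is a $j$-envelope. We write $\Ltr(V_\bullet)$ for the complex with $\Ltr(V_a)$ in degree $a+1$.
\end{defi}

\noindent
By resolution and noetherian induction, every projective scheme is covered by a smooth projective one through a map which is surjective on points over all fields. Hence every truncated $j$-hyperenvelope extends to a full one.

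\begin{theo}\label{equiv}
For $j,w\ge0$ the following conditions on $k$ are equivalent.

\itm (i) $k$ satisfies $D(j,-w)$.

\itm (ii) $\Phi_w(\Ltr(V_\bullet))=0$ for every $j$-hyperenvelope $V_\bullet$.

\itm (iii) $\Phi_w(P)=0$ for every connective complex $P$ in $\cB$ such that $P(L)$ is acyclic for all $L\in\cC_j$ containing $k$.

\itm If they hold with $w=0$, then $k$ satisfies $D(j+r,r)$ for all $r\ge0$.
\end{theo}

\pf Let $\cS\subset\cB$ consist of the presheaves which vanish on all $L\in\cC_j$ containing $k$. Fix such a field $L$.

\claim1 If $X\to Y$ is a $(j+r)$-envelope, then $Z_r(X/Y)$ has homology in $\cS$.

\medskip
Sort the prime cycles by the image $y\in Y_L$ of their generic point. This splits $Z_r(X/Y)(L)$ into a direct sum over the points $y$ of dimension $s\le r$. The summand of $y$ is the complex of $(r-s)$-cycles on the powers of the fibre $X_y$ over $\kappa(y)$. By (1.0.1) we have $\kappa(y)\in\cC_{j+r}$, so $X_y$ has a rational point. Inserting this point as a first coordinate contracts the summand.

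\claim2 If $V_\bullet$ is a $j$-hyperenvelope, then $\Ltr(V_\bullet)$ has homology in $\cS$.

\medskip
We construct Galois equivariant maps $\sigma:V_a(\overline L)\to V_{a+1}(\overline L)$ with $d_0\sigma=\mathrm{id}$ and $d_{\mu+1}\sigma=\sigma d_\mu$, by induction on $a\ge-1$. For a representative $v$ of a Galois orbit, the tuple $(v,\sigma d_0v,\dots,\sigma d_av)$ is a point of the matching scheme over $L(v)\in\cC_j$. Let $\sigma v$ be a lift over $L(v)$. Then $\sigma$ is an equivariant contraction of $\Z[V_\bullet(\overline L)]$. So it contracts the invariants, which form the complex of zero-cycles on $V_{\bullet,L}$.

\claim3 If $P\in\cS$ and $p\in P(V)$, then $p$ dies on a smooth projective $j$-envelope $V'\to V$.

\medskip
The smooth projective $V$-schemes on which $p$ dies are stable under finite disjoint unions. Since $P\in\cS$, each point of $V$ over a field in $\cC_j$ lifts to one of them. If none of them were a $j$-envelope, an ultraproduct as in Lemma \ref{spread} (a) would give a point lifting to none.

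\medskip
By Claims 1 and 2 and Lemma \ref{cycles}, (iii) implies (i) and (ii), and for $w=0$ it implies $D(j+r,r)$. Conversely, take $p$ and $V'\to V$ as in Claim 3, and extend $V'\to V$ to a $j$-hyperenvelope $V_\bullet$. Then $p$ defines maps $Z_0(V'/V)\to P$ and $\Ltr(V_\bullet)\to P$ whose images contain $p$. So by Lemma \ref{shift} each of (i) and (ii) implies (iii). q.e.d.

\begin{coro}\label{algcl}
An algebraically closed field $k$ satisfies $D_0$.
\end{coro}

\pf By the theorem of Suslin and Voevodsky (\cite{SV}, \cite[Lecture 10]{MVW}), the dual of $\Phi_0(\Ltr(V))$ is $\RG_\et(V,\Lambda)$, functorially in $V$. A $0$-hyperenvelope is a hypercovering for the $h$-topology, and $h$-cohomology with coefficients in $\Lambda$ is \'etale cohomology \cite[\S10]{SV}. So \ref{equiv} (ii) holds for $j=w=0$, and we get $D(r,r)$ for all $r\ge0$. q.e.d.

\begin{rem}
\rm The use of (1.0.1) in Claim 1 is a counterpart, in all homological degrees, of Izquierdo's device \cite{Iz} of passing to the algebraic closure of the field generated by the entries of a symbol.
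\end{rem}

\section{Rigidity on analytic discs}

From now on a \emph{complete field} is a field which is complete for a non-trivial non-archimedean absolute value with countable value group and residue characteristic zero. Analytic spaces are those of Berkovich \cite{Be}, and their cohomology is that of the underlying topological space. The cohomological dimension of this space is at most the analytic dimension. The fields $\cH(x)$ are again complete fields.

We extend a presheaf $P$ on smooth $k$-schemes to locally ringed spaces $O$ over $k$, and so to $k$-algebras, by $P(O)=\varinjlim_{O\to W}P(W)$ with $W$ smooth. This is exact in $P$ on filtered colimits of smooth algebras, which by Popescu's theorem include all regular noetherian $k$-algebras. Transfers and homotopy invariance are inherited over every extension field of $k$.

Throughout this section $G$ is a homotopy invariant presheaf of $\Lambda$-modules with transfers. If $R$ is a henselian local ring with residue field $\kappa$, and $R$ is a filtered colimit of smooth algebras, then
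$$
G(R)\cong G(\kappa).\leqno(3.0.1)
$$
For henselizations of smooth algebras this is the rigidity theorem of Suslin, Gabber and Suslin--Voevodsky (\cite[Theorem 4.4]{SV}; see \cite{AD} for arbitrary fields). The general case follows by a limit.

We begin with an analytic form of the pairing introduced by Suslin \cite{Su}.

\begin{lem}\label{pairing}
Let $W$ be a smooth affine curve over a complete field $L$, let $\beta\in G(W)$, and let $O\subset W^\an$ be open. There is a homomorphism $\lambda_\beta:H^1_c(O,\cO^\times)\to G(L)$ with the following properties.

\itm (a) It sends the class of a closed point $x$ to $\Tr_{L(x)/L}\beta(x)$.

\itm (b) It is compatible with shrinking $O$. It does not change if $W$ is replaced by an \'etale $W$-scheme $W'$, and $O$ by an open subset of $W'^{\an}$ mapping isomorphically onto $O$.

\itm Moreover, if $g$ is meromorphic on $O$ and $|g-1|<1$ outside a compact subset, then the class of $\dv g$ in $H^1_c(O,\cO^\times)$ is divisible by $\ell$.
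\end{lem}

\pf Let $\overline W$ be the smooth compactification and $W_\infty$ its reduced boundary. The formula in (a) defines a homomorphism $\Pic(\overline W,W_\infty)\to G(L)$ \cite[Theorem 3.1]{SV}. An element of $H^1_c(O,\cO^\times)$ is a line bundle on $O$ with a trivialization outside a compact set. Extending it by the trivial bundle and applying GAGA, we obtain an element of $\Pic(\overline W,W_\infty)$. This defines $\lambda_\beta$.

For (b), let $\pi:\overline W{}'\to\overline W$ be the induced finite map. Push-forward on relative Picard groups is the norm of line bundles. The given copy of $O$ is open and closed in $\pi^{-1}(O)$, so the norm of the extension to $\overline W{}'$ is the extension to $\overline W$.

Finally, up to sign the class of $\dv g$ is that of the trivial bundle with the trivialization $g$ outside the compact set. There $g$ is an $\ell$-th power, by the binomial series. q.e.d.

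\medskip\noindent
For discrete valuations the next result is due to Jannsen \cite{Ja}. We give a proof which covers real valuations.

\begin{prop}\label{dense}
Let $L_0$ be a dense subfield of a complete field $L$ which is algebraically closed in $L$, and let $G$ be defined over $L_0$. Then $W(L_0)$ is dense in $W(L)$ for every smooth $L_0$-variety $W$, and $G(L_0)\to G(L)$ is bijective.
\end{prop}

\pf Near a point of $W(L)$, \'etale coordinates identify $W_L^\an$ with an open polydisc. A point of $W(L)$ with coordinates in $L_0$ is algebraic over $L_0$, so it lies in $W(L_0)$. This gives the density.

Let $\beta\in G(W)$. Two $L$-points of the polydisc lie on a line, which meets the polydisc in an open disc $O$. This disc is open in the analytification of a curve mapping to $W_L$. If the points are $a,b\in O$, then $g=(T-a)/(T-b)$ satisfies $|g-1|<1$ for $|T-b|>|a-b|$. So $\beta(a)=\beta(b)$ by Lemma \ref{pairing}, and $\beta:W(L)\to G(L)$ is locally constant. As $L$ is a filtered colimit of smooth $L_0$-algebras, density now gives both surjectivity and injectivity. q.e.d.

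\medskip
Let $X$ be a smooth strictly affinoid space, or an open subset of $Y^\an$ for a smooth variety $Y$. Its local rings are regular and henselian, and their residue fields are henselian and dense in $\cH(x)$ \cite[\S2]{Be}. For a presheaf $P$ let $P_X$ be the sheaf on $X$ associated to $O\mapsto P(O)$. Its stalks are the groups $P(\cO_{X,x})$. We drop the index $X$ in cohomology groups.

An \emph{\'etale neighbourhood} of $y\in Y^\an$ is an affine \'etale $Y$-scheme $W$ with a point $w\in W^\an$ over $y$ such that $\cH(w)=\cH(y)$. Then $W^\an\to Y^\an$ is a local isomorphism at $w$ \cite[3.4.1]{Be}. Let $\cO_y^h$ be the colimit of the rings $\cO(W)$. It is a henselian local ring whose residue field is henselian and dense in $\cH(y)$. A henselian real valued field of characteristic zero is algebraically closed in its completion. So (3.0.1) and Proposition \ref{dense} give
$$
G_{X,x}\cong G(\cH(x)),\qquad G(\cO^h_y)\cong G(\cH(y)).\leqno(3.2.1)
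$$
Thus a section $\gamma$ of $G_X$ is determined by its values $\gamma(x)\in G(\cH(x))$, and on $Y^\an$ it comes locally from \'etale neighbourhoods.

If $\pi:Y'\to Y$ is finite \'etale, then $\cO^h_y\times_YY'$ is the product of the rings $\cO^h_{y'}$ for $y'$ over $y$. Hence the transfers of $G$ define a map of sheaves $\Tr_\pi:\pi_*G_{Y'^{\an}}\to G_{Y^\an}$, given on values by $\sum_{y'}\Tr_{\cH(y')/\cH(y)}\gamma(y')$.

\begin{lem}\label{recip}
Let $O\subset\A^{1,\an}_L$ be open, and let $\gamma\in H^0(O,G)$. For a finite divisor $Z=\sum n_xx$ on $O$ put $\langle\gamma,Z\rangle=\sum n_x\Tr_{L(x)/L}\gamma(x)$. If $g$ is meromorphic on $O$ and $|g-1|<1$ outside a compact subset, then $\langle\gamma,\dv g\rangle=0$.
\end{lem}

\pf Cover $O$ by open sets $O_\mu$ on which $\gamma$ comes from an element $\beta_\mu$ over an \'etale neighbourhood. Since $H^2_c$ vanishes on $O$, the sequence
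$$
\bigoplus_{\mu,\nu}H^1_c(O_\mu\cap O_\nu,\cO^\times)\to\bigoplus_\mu H^1_c(O_\mu,\cO^\times)\to H^1_c(O,\cO^\times)\to0
$$
is exact, and the same holds for any open covering of any open subset. By (3.2.1), near each point of $O_\mu\cap O_\nu$ the elements $\beta_\mu$ and $\beta_\nu$ agree on a common \'etale neighbourhood. By \ref{pairing} (b) the maps $\lambda_{\beta_\mu}$ therefore glue to a homomorphism $H^1_c(O,\cO^\times)\to G(L)$. It sends the class of $Z$ to $\langle\gamma,Z\rangle$, and the class of $\dv g$ is divisible by $\ell$. q.e.d.

\begin{theo}\label{disc}
Let $L$ be a complete field, let $r>0$, and let $\D=\{|T|\le r\}\subset\A^{1,\an}_L$. Then $H^0(\D,G)=G(L)$, and $H^m(\D,G)=0$ for $m>0$.
\end{theo}

\pf A section $\gamma$ over $\D$ extends to a larger open disc. For $z\in\D$ let $\tau\in\cH(z)$ be the value of $T$. Lemma \ref{recip} over $\cH(z)$, with $g=(T-\tau)/T$, shows that $\gamma(z)$ is the image of $\gamma(0)$. This proves the assertion on $H^0$. It remains to treat $H^1$.

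The space $\D$ is a compact real tree. Since $|L^\times|$ is countable, the points of type 3 of radius less than $r$ are dense in every segment. Such a point $x$ cuts $\D$ into an inner and an outer closed piece, which meet in $x$. Let $\delta_x:G_x\to H^1(\D,G)$ be the Mayer--Vietoris map of this covering.

\claim1 The images of the maps $\delta_x$ generate $H^1(\D,G)$.

\medskip
We cut along points of type 3, as in \cite{Meh}. Let $c\in H^1(\D,G)$. Each point has an open neighbourhood whose boundary consists of finitely many points as above, and on whose closure $c$ vanishes. Choose finitely many of these covering $\D$, and let $S$ be the union of their boundaries. Then $\D\setminus S$ has finitely many components, and $c$ vanishes on their closures. Each point of $S$ lies in exactly two of the closures. The Mayer--Vietoris sequence of this closed covering gives $c=\sum_{x\in S}\delta_x(\gamma_x)$.

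\claim2 It suffices to show $\delta_x=0$ when $x$ is the point $\{|T|=\rho\}$ with $\rho\notin\sqrt{|L^\times|}$.

\medskip
The point $x$ corresponds to a Galois orbit of discs over $\overline L$. Let $L'$ be the fixed field of the stabilizer of one of them. This disc has a centre in $L'$, namely the average of the $L'$-conjugates of any algebraic centre; here we use that the residue characteristic is zero. It defines a point $x'\in\D_{L'}$ over $x$ with $\cH(x')=\cH(x)$. The projection $\pi:\D_{L'}\to\D$ is a local isomorphism at $x'$ and respects the inner and outer directions. Hence $\Tr_\pi$ carries $\delta_{x'}(\gamma)$ to $\delta_x(\gamma)$. A translation moves the centre to $0$.

\claim3 For $x$ as in Claim 2, every $\gamma\in G_x$ extends to the outer piece $\{\rho\le|T|\le r\}$.

\medskip
The germ $\gamma$ is defined on an annulus $B=\{\rho_1<|T|<\rho_2\}$ around $x$. For large $N$ we can choose $b\in L^\times$ with $|b|^{1/N}$ so close to $\rho$ that $|b|^{1/(N-1)}$ and all numbers $(|b|u)^{1/N}$ with $\rho\le u\le r$ lie in $(\rho_1,\rho_2)$. Let $\pi:\Gm\to\Gm$ be the map $T\mapsto T^N/b$. The preimage of the outer piece lies in $B$, so
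$$
\gamma'=\Tr_\pi(\gamma)-\langle\gamma,\dv(T^{N-1}+b)\rangle
$$
is a section over the outer piece. Let $\tau\in\cH(x)$ be the value of $T$. Computing over $\cH(x)$ we have
$$
\gamma'(x)-\gamma(x)=\langle\gamma,\dv g\rangle,\qquad g=\frac{T^N-b\tau}{(T-\tau)(T^{N-1}+b)}.
$$
All roots of the three polynomials lie in $B$. One has $|g-1|<1$ if $|T|$ is larger than all these roots, and also if it is smaller than all of them. So $\gamma'(x)=\gamma(x)$ by Lemma \ref{recip}.

\medskip
Claim 3 gives $\delta_x=0$, and the theorem follows. q.e.d.

\section{Comparison with rigid analytic motives}

Let $K$ be a complete field. For a rigid analytic space $S$ let $\mathrm{RigSH}(S)$ be the stable motivic category for the Nisnevich topology \cite{Ay}, \cite[\S2.1]{AGV}. It is obtained from Nisnevich sheaves of spectra on smooth rigid spaces over $S$ by contracting the unit disc and inverting $\PP^{1,\an}$. Quasi-compact smooth spaces over an affinoid $S$ define compact objects. There is a monoidal, colimit preserving functor $\mathrm{An}^*:\mathrm{SH}(K)\to\mathrm{RigSH}(K)$ induced by $Y\mapsto Y^\an$ \cite[\S2.2]{AGV}.

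We represent an object of $\DM(K)$ by a Nisnevich local and $\A^1$-local complex. By the cancellation theorem \cite{Vo2}, an effective motive $N$ has an underlying motivic spectrum $\mathbf N$ whose terms are $E_r=N(r)[2r]$.

\begin{theo}\label{comp}
For a compact object $N$ of $\DM(K)$, the map $\RG(K,N)\to\RG(K,\mathrm{An}^*\mathbf N)$ is an isomorphism.
\end{theo}

\pf The following claims are proved for all complete fields $K$. In them $E$ denotes a complex of presheaves with transfers whose cohomology presheaves are homotopy invariant.

\claim1 If $U$ is a smooth affinoid space and $\D$ is the unit disc, then $\RG(U,E)\simeq\RG(U\times\D,E)$.

\medskip
The projection is a map of compact Hausdorff spaces, with fibre $\D_{\cH(u)}$ over $u$. By (3.2.1) the restriction of $E_{U\times\D}$ to this fibre is quasi-isomorphic to the complex defined by $E$ over $\cH(u)$. Now apply topological proper base change and Theorem \ref{disc}.

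\medskip
Call a presheaf with transfers $P$ \emph{locally trivial} if $P(\cO_y^h)=0$ for all smooth $Y$ and all $y\in Y^\an$. These presheaves form a Serre subcategory $\cS$ closed under direct sums. For $P\in\cS$ all sheaves $P_X$ vanish, since every morphism $\Spec\cO_{X,x}\to Y$ factors through some $\Spec\cO_y^h$.

\claim2 If $P$ is a connective complex with homology in $\cS$, then $C_*P(K)$ is acyclic.

\medskip
Put $E=C_*P$. Let $\Delta^m_\circ\subset\Delta^{m,\an}$ be the polydisc on which all barycentric coordinates have absolute value at most $1$. Consider the square of simplicial complexes of $\Lambda$-modules
$$
\begin{CD}
P(\Delta^\bullet)@>>>\RG(\Delta_\circ^\bullet,P)\\
@VVV @VVV\\
E(\Delta^\bullet)@>>>\RG(\Delta_\circ^\bullet,E).
\end{CD}
$$
The left arrow is a quasi-isomorphism on total complexes. The bottom arrow is one in each simplicial degree, because both sides are $E(K)$ by Claim 1. The upper right corner is acyclic. So $C_*P(K)$ is acyclic.

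\claim3 Let $Q\in\DM(K)$ have finitely many non-zero cohomology sheaves, and assume $\RG(L,Q)=0$ for all complete fields $L\supset K$. Then $\RG(K,Q\otimes N')=0$ for all $N'\in\DM(K)$.

\medskip
We may assume $N'=M(Z)$ with $Z$ smooth. By (3.2.1) the cohomology sheaves of $Q$ lie in $\cS$. So it suffices to apply Lemma \ref{shift} to $\Phi(P)=\RG(K,M(P)\otimes M(Z))$, and we check its assumption.

A section over $Y$ of a presheaf $P\in\cS$ dies on a disjoint union $W\to Y$ of \'etale neighbourhoods of all points of $Y^\an$. It therefore defines a map to $P$ from
$$
B(W/Y)=[\cdots\to\Ltr(W\times_YW)\to\Ltr(W)\to\Ltr(Y)].
$$
Let $R$ be any of the rings $\cO_{y'}^h$. A finite local $R$-scheme is henselian, and its residue field is a henselian real valued extension of $K$. So each morphism from it to $Y$ lifts to $W$. By the proof of \cite[Proposition 6.12]{MVW}, this lifting property implies that $B(W/Y)(R)$ is exact. Hence $B(W/Y)$ has homology in $\cS$. The same holds for $B(W\times Z/Y\times Z)$, whose Suslin complex over $K$ is $\Phi(B(W/Y))$. By Claim 2 this complex is acyclic, as required.

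\claim4 For $N'\in\DM(K)$ the map $\RG(\PP^1,N'(1))\to\RG(\PP^{1,\an},N'(1))$ is an isomorphism.

\medskip
Choose $\rho\notin\sqrt{|K^\times|}$, and let $x$ be the point $\{|T|=\rho\}$. Then $\kappa=\cO_x^h$ is the henselization of $K(T)$ at $x$. The line $\PP^{1,\an}$ is the union of two closed discs meeting in $x$. Compare this covering with the standard covering of $\PP^1$. By Theorem \ref{disc} and (3.2.1), we have to show that
$$
\RG(\Gm,N'(1))\longrightarrow\RG(\kappa,N'(1))\leqno(4.1.1)
$$
is an isomorphism.

For a smooth curve $C$, the motive $M(C)^\vee(1)=M^c(C)[-2]$ is effective. So duality and cancellation give $N'\otimes\iHom(M(C),\Lambda(1))\cong\iHom(M(C),N'(1))$. Hence the cone of (4.1.1) is $\RG(K,Q\otimes N')$, where $Q$ is the cone of
$$
\iHom(M(\Gm),\Lambda(1))\longrightarrow\varinjlim_C\iHom(M(C),\Lambda(1))
$$
and $C$ runs through the \'etale neighbourhoods of $x$ in $\Gm$. For a field $L\supset K$ put $R=\kappa\otimes_KL$. Then $\RG(L,Q)$ is the cone of $\RG(\mathbb G_{m,L},\Lambda(1))\to\RG(R,\Lambda(1))$. The cohomology of $\Lambda(1)$ is $H^a_\et(-,\mu_\ell)$ in degrees $a\le1$, it is $\Pic/\ell$ in degree $2$, and it vanishes otherwise. In particular $Q$ is bounded. By Claim 3 it suffices to show, for complete $L$, that
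$$
H^*_\et(\mathbb G_{m,L},\mu_\ell)\cong H^*_\et(R,\mu_\ell)\quad\text{and}\quad\Pic(R)/\ell=0.\leqno(4.1.2)
$$

The ring $\kappa\otimes_K\overline K$ is a henselian field with algebraically closed residue field of characteristic zero and value group $|\overline K{}^\times|\times\rho^\Z$. Its algebraic closure is therefore generated by the roots of $T$, and it has the same \'etale cohomology as $\mathbb G_{m,\overline K}$. Invariance under extension of algebraically closed fields and the Hochschild--Serre spectral sequence give the first part of (4.1.2).

For the second part, extend the valuation of $L$ to $L(T)$ by giving $T$ a value infinitesimally smaller than $\rho$. This value is rationally independent of $|L^\times|$. Let $L_2$ be the henselization. The argument just given shows that $H^*_\et(\mathbb G_{m,L},\mu_\ell)\cong H^*_\et(L_2,\mu_\ell)$. Since $\rho\notin\sqrt{|K^\times|}$, the valuation restricts to $x$ on $K(T)$, so $\kappa\subset L_2$. We get a map $R\to L_2$, and it is bijective on $H^2_\et(-,\mu_\ell)$. The subgroup $\Pic(R)/\ell$ of $H^2_\et(R,\mu_\ell)$ dies in the field $L_2$. Hence it is zero.

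\claim5 For $N'\in\DM(K)$ and $r\ge0$ one has $\RG((\PP^1)^r,N'(r))\simeq\RG((\PP^{1,\an})^r,N'(r))$.

\medskip
This is trivial for $r=0$. For $r>0$ let $\pi:Y\times\PP^1\to Y=(\PP^1)^{r-1}$ be the projection, and put $E'=\iHom(M(\PP^1),N'(r))$. The natural map $E'_{Y^\an}\to R\pi_*N'(r)_{(Y\times\PP^1)^\an}$ is a quasi-isomorphism on stalks, by proper base change, (3.2.1), and Claim 4 over the fields $\cH(y)$. As $E'=(N'(1)\oplus N'[-2])(r-1)$, we conclude by induction.

\claim6 Let $E$ be cohomologically bounded below. Then the presheaf $E^\an:U\mapsto\RG(U,E)$ on smooth affinoid spaces is the motivic localization of the left Kan extension $E^{\mathrm{pre}}$ of $E$ along $Y\mapsto Y^\an$.

\medskip
There is a natural map $E^{\mathrm{pre}}\to E^\an$. On both sides the colimit over the affinoid neighbourhoods of a point $u\in U$ is $E(\cO_{U,u})$. So every cohomology class of the cone over $U$ dies on a neighbourhood of each point, hence on a finite affinoid covering. Thus the map is a local equivalence. By Claim 1 it remains to see that $E^\an$ satisfies Nisnevich descent; being bounded below, it is then hypercomplete.

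Let $U'\to U$ be a Nisnevich covering by an affinoid space, with \v Cech nerve $p_\bullet:U'_\bullet\to U$. The fibre over $u\in U$ is the spectrum of a finite \'etale $\cH(u)$-algebra $A$ which has $\cH(u)$ as a factor. By (3.2.1), the stalk of $Rp_{\bullet*}E_{U'_\bullet}$ at $u$ is the cosimplicial object $E(A^{\otimes(\bullet+1)})$. It is a split resolution of $E(\cH(u))$. Since $E$ is bounded below, descent follows.

\medskip
We can now finish the proof. By the Beilinson--Lichtenbaum theorem, motivic cohomology with coefficients in $\Lambda$ vanishes in negative degrees. By duality it follows that $E_r=N(r)[2r]$ is bounded below if $N$ is the motive of a smooth projective variety, and hence if $N$ is any compact object. By Claim 6, $\mathrm{An}^*\mathbf N$ is the spectrum associated to the sequence $(E_r^\an)$. By compactness,
$$
\RG(K,\mathrm{An}^*\mathbf N)=\varinjlim_r\ \mathrm{Map}((\PP^{1,\an})^{\wedge r},E_r^\an).
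$$
The smash power is a stable summand of the product. So by Claim 5 the $r$-th term is $\mathrm{Map}((\PP^1)^{\wedge r},E_r)=\RG(K,N)$, compatibly with the transition maps. q.e.d.

\begin{coro}\label{locconst}
Let $S$ be a smooth $K$-variety, and let $(\mathcal V_a)_{-1\le a\le m}$ be a truncated augmented semi-simplicial scheme whose terms are smooth and projective over $S$. For $w\ge0$, the isomorphism class of $\Phi_w(\Ltr(\mathcal V_{\bullet,s}))$ is a locally constant function of $s\in S(K)$.
\end{coro}

\pf Let $C_s\in\mathrm{SH}(K)$ be the finite total object of the diagram of spectra $\Sigma^\infty(\mathcal V_{a,s})_+$. The spectrum underlying the motive in question is $H\Lambda(w)[w]\wedge C_s$ \cite{RO}. By Theorem \ref{comp},
$$
\Phi_w(\Ltr(\mathcal V_{\bullet,s}))\simeq\RG(K,\mathrm{An}^*H\Lambda(w)[w]\wedge\mathrm{An}^*C_s).
$$
Over an affinoid neighbourhood $U$ of $s$, the spaces $\mathcal V_a^\an$ define a compact object of $\mathrm{RigSH}(U)$ with fibres $\mathrm{An}^*C_{s'}$. We now use the spreading out theorem of Ayoub, Gallauer and Vezzani (\cite[\S2.8]{AGV}; see also \cite{BV}): on a sufficiently small neighbourhood of a rational point, a compact object is isomorphic to the pull-back of its fibre at this point. So $\mathrm{An}^*C_{s'}\cong\mathrm{An}^*C_s$ for $s'$ near $s$. q.e.d.

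\begin{rem}
\rm Claim 2 is patterned on Voevodsky's proof that a Nisnevich locally trivial presheaf with transfers has zero motive. Ayoub \cite{Ay} proved rigid analytic analogues of the homotopy invariance and cancellation theorems. Theorem \ref{comp} is close in spirit to the restriction isomorphism for relative zero-cycles of Kerz, Esnault and Wittenberg \cite{KEW}. Its proof needs $N$ to be effective, in Claim 3. This is why cycles of positive dimension were reduced to zero-cycles in Theorem \ref{equiv}.
\end{rem}

\section{Completions and tower fields}

\begin{theo}\label{completion}
Let $F$ be a dense subfield of a complete field $K$. If $F$ satisfies $D_n$, then so does $K$.
\end{theo}

\pf The algebraic closure $K_0$ of $F$ in $K$ satisfies $D_n$ by Proposition \ref{trdeg}. By the last assertion of Theorem \ref{equiv}, it suffices to prove $D(j,j-n)$ for $K$ when $j\le n$. Put $w=n-j$, let $V_\bullet$ be a $j$-hyperenvelope over $K$, and fix $m\ge0$. By \ref{equiv} (ii) we have to show that $H_m\Phi_w(\Ltr(V_\bullet))=0$. Since $\Phi_w$ preserves connectivity, this group does not change if we omit the terms $V_a$ with $a>m$.

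Write $K$ as a filtered colimit of smooth $K_0$-algebras. By Lemma \ref{spread} (a), the truncation $(V_a)_{a\le m}$ is the fibre at a point $s\in S(K)$ of a truncated $j$-hyperenvelope $\mathcal V_\bullet$ over a smooth affine $K_0$-variety $S$. By Corollary \ref{locconst} and the density of $S(K_0)$ in $S(K)$, we may replace $s$ by a point $s_0\in S(K_0)$. By Proposition \ref{dense}, applied to the cohomology presheaves of the motive of $\mathcal V_{\bullet,s_0}$ twisted by $w$, we may then replace $K$ by $K_0$. Finally, $\mathcal V_{\bullet,s_0}$ extends to a $j$-hyperenvelope over $K_0$. So the group vanishes by \ref{equiv} (ii) for $K_0$. q.e.d.

\begin{coro}\label{tower}
If $k$ satisfies $D_n$, then $k((t))$ satisfies $D_{n+1}$. A tower field of dimension $n$, and each of its finite extensions, satisfies $D_n$ for every prime $\ell$.
\end{coro}

\pf The field $k(t)$ satisfies $D_{n+1}$ by Proposition \ref{trdeg}, and it is dense in $k((t))$. The second assertion follows by induction from this, Corollary \ref{algcl} and Proposition \ref{trdeg}. q.e.d.

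\medskip\noindent\textbf{Proof of Theorem \ref{main}}\
The schemes in (b) are $i$-envelopes of $\Spec F$, and those in (c) are $1$-envelopes. A hypersurface of degree $d$ in $\PP^N$ with $d^i\le N$ is an $i$-envelope as well. So (b), (c) and the property $C_i^q$ for $i+q\ge n$ follow from Corollary \ref{tower} and Theorem \ref{norms}.

For the remaining assertions we note that $F$ has a valuation $v$ with residue field $k$ and value group $\Gamma\cong\Z^n$. Indeed, at each step of the tower $F_a$ has a valuation with value group $\Z^{d_a}$ whose residue field is finite over $F_{a-1}$. Compose it with an extension of the valuation already constructed on $F_{a-1}$. The henselization of $F$ at $v$ has absolute Galois group $\widehat\Z^n$, so $\mathrm{cd}(F)\ge n$. The opposite inequality is the standard bound for function fields and Laurent series fields.

Now let $i+q<n$, and choose $t_1,\dots,t_n\in F^\times$ whose values form a basis of $\Gamma$. The homomorphism $K_n^M(F)\to\bigwedge^n\Gamma$ induced by $v$ shows that $\{t_1,\dots,t_n\}\ne0$ in $K^M_n(F)/2$. Let $X\subset\PP^N$ be the quadric of the Pfister form $\langle\!\langle t_{q+1},\dots,t_n\rangle\!\rangle$. Here $N=2^{n-q}-1\ge2^i$. The symbol $\{t_{q+1},\dots,t_n\}$ vanishes modulo $2$ over every residue field of $X$. By the projection formula its product with $N_q(X/F)$ is zero modulo $2$. Hence $\{t_1,\dots,t_q\}\notin N_q(X/F)$, and $F$ is not $C_i^q$. q.e.d.

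\end{document}
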